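\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks,linkcolor=red!50!black,citecolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{mdresult}{Result}
\theoremstyle{definition}
\newtheorem{mdproblem}{Problem}
\newtheorem{mdalgorithm}{Algorithm}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=gray!20,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\newenvironment{Problem}{\begin{mdframed}[backgroundcolor=green!8]\begin{mdproblem}}{\end{mdproblem}\end{mdframed}}
\newenvironment{Algorithm}{\begin{mdframed}\begin{mdalgorithm}}{\end{mdalgorithm}\end{mdframed}}

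\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Bunch}{\operatorname{Bunch}}
\newcommand{\src}{\operatorname{src}}
\newcommand{\snk}{\operatorname{snk}}

\title{Exponential Stretch Lower Bounds for Fully Dynamic\\ Distance Oracles via Recursive Batching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a static or decremental graph, a distance oracle can achieve stretch $O(k)$ while spending about $n^{1/k}$ time per edge. When edges are both inserted and deleted, the best stretch known for this time budget is $k^{O(k)}$, due to Forster, Goranci, Nazari, and Skarlatos [ESA'23]. The known conditional lower bounds only force stretch $\Omega(k)$. It has remained open whether stretch $\poly(k)$ is possible.

\paragraph{Our Result:} We show that it is not, assuming the $3$-uniform hyperclique hypothesis (which holds if Max-3-SAT has no $2^{(1-\Omega(1))n}$-time algorithm). For every constant $\alpha\geq 2$, a fully dynamic oracle with stretch $\alpha$ and polynomial preprocessing time needs
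\[
m^{\Omega(1/\log\alpha)}
\]
amortized time per operation. Equivalently, time $m^{1/k}$ forces stretch $2^{\Omega(k)}$. The bound holds for one fixed pair of vertices in an unweighted undirected graph, for randomized algorithms, and even offline. Its exponent is within an $O(\log\log\alpha)$ factor of the known online upper bound. We also give an offline algorithm with stretch $6^k$ and amortized time $\Ot(m^{3/k})$, so in the offline setting the exponent is $\Theta(1/\log\alpha)$.

The main idea is to run a recursion over batches inside a reduction. Assadi, Khanna, and Kiss [SODA'25] used a related recursion to speed up dynamic matching.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A fully dynamic distance oracle processes edge insertions and deletions in an undirected graph and answers distance queries in between. It has \emph{stretch} $\alpha$ if every answer lies between the true distance and $\alpha$ times the true distance. This paper is about how fast such an oracle can be when $\alpha$ is a large constant.

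Without updates, the oracle of Thorup and Zwick~\cite{TZ05} has stretch $2k-1$ and is built in $\Ot(mn^{1/k})$ time. With deletions only, Chechik~\cite{Che18} obtained essentially the same trade-off. Fully dynamic oracles with very small update time came later~\cite{FGH21,CZ23,FGNS23,KMP24,HLS24}, and their stretch is far worse. For amortized time $\Ot(n^{1/k})$, the best bound we know of is stretch $k^{O(k)}$, against an oblivious adversary~\cite{FGNS23}. For deterministic worst-case time $n^{1/k}$, it is $2^{\poly(k)}$~\cite{HLS24}. Even in the \emph{offline} setting, where all operations are given in advance, the known stretch is $k^{O(k)}$~\cite{CGHPS20}. All of these algorithms use a hierarchy, and each level multiplies the stretch of the one before it.

The lower bounds have not explained this loss. Under the 3SUM or APSP conjectures, stretch $\alpha$ needs time $m^{\Omega(1/\alpha)}$~\cite{ABKZ22}, with sharper constants under 3SUM in~\cite{JX23,ABF23}. This matches the \emph{static} trade-off. Thus, if $m^{\rho(\alpha)}$ is the best time per operation for stretch $\alpha$, the state of the art has been
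\begin{equation}\label{eq:gap}
\Omega\Big(\frac{1}{\alpha}\Big)\;\leq\;\rho(\alpha)\;\leq\;O\Big(\frac{\log\log\alpha}{\log\alpha}\Big).
\end{equation}
In particular, it was open whether stretch $O(k)$, or any $\poly(k)$, can be maintained in $m^{1/k}$ time. We answer this question by a reduction from the following problem.

\begin{definition}[Simplex Detection]\label{def:simplex}
Fix $h\geq 2$. An instance of \textbf{$h$-Simplex} has sets $V_0,\ldots,V_h$ of size $N$ and, for each $i$, a set of \textbf{faces} $E_i\subseteq\prod_{l\neq i}V_l$. For $x\in V_0\times\cdots\times V_h$, let $x_{-i}$ be $x$ without its $i$-th coordinate. We call $x$ a \textbf{simplex} if $x_{-i}\in E_i$ for all $i$. The task is to decide whether a simplex exists.
\end{definition}

For $h\geq 3$, the \textbf{$h$-Simplex Hypothesis} says that there is no $\delta>0$ for which a randomized algorithm solves this problem in $O(N^{h+1-\delta})$ time. It is a case of the standard hyperclique hypothesis~\cite{LVW18}, and it follows from the hardness of Max-$h$-SAT (Fact~\ref{fact:maxsat}). The case $h=2$ is triangle detection. There the hypothesis is made only for combinatorial algorithms, and it is equivalent to the combinatorial Boolean matrix multiplication (BMM) conjecture~\cite{VW18}.

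\subsection{Our Contribution}

We show that the exponential loss in the known algorithms cannot be avoided.

\begin{result}\label{res:main}
Assume the $h$-Simplex Hypothesis for some $h\geq 3$. For every constant $\alpha\geq 2$, every fully dynamic distance oracle with stretch $\alpha$ and polynomial preprocessing time needs
\[
m^{\Omega(1/\log\alpha)}
\]
amortized time per operation. This holds for randomized offline algorithms that only report the distance between one fixed pair of vertices in an unweighted graph.
\end{result}

The constant in the $\Omega$ depends only on $h$. For $h=3$, the exponent is $1/(4k+3)-o(1)$, where $k=\lceil\log_{5/3}(3\alpha)\rceil$. For combinatorial oracles, the BMM conjecture gives $1/(3k+2)-o(1)$, where $k=\lceil\log_2(3\alpha)\rceil$.

Result~\ref{res:main} rules out stretch $2^{o(k)}$ in time $m^{1/k}$. It improves the left side of~\eqref{eq:gap} exponentially and shows that the exponent of~\cite{FGNS23} is optimal up to an $O(\log\log\alpha)$ factor. It also separates the fully dynamic problem from the amortized decremental one. The same lower bound applies to the \emph{worst-case} time of incremental and decremental oracles (Corollary~\ref{cor:partial}). Moreover, polylogarithmic stretch in polylogarithmic time would solve $h$-Simplex in $N^{h+1-\Omega(1/\log\log N)}$ time (Corollary~\ref{cor:subpoly}).

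In the offline setting we remove the remaining $\log\log\alpha$ factor.

\begin{result}\label{res:offline}
For every fixed $k\geq 1$, there is a randomized offline fully dynamic all-pairs distance oracle for weighted graphs with stretch $6^k$ and amortized time $\Ot(m^{3/k})$.
\end{result}

Two limitations should be noted. Result~\ref{res:main} is conditional, and its hypothesis is not the one used in~\cite{ABKZ22,JX23,ABF23}. We do not claim it under 3SUM, APSP, or OMv. Also, for \emph{online} oracles we leave open where the optimal stretch lies between $2^{\Omega(k)}$ and $2^{O(k\log k)}$.

\subsection{Our Reduction at a High Level}

Consider triangle detection, and cut each of the three parts into blocks of $b$ vertices. For a triple of blocks $X,Y,Z$, insert the $O(b^2)$ edges between $X$ and $Z$ and between $Z$ and $Y$. An edge $(x,y)$ between $X$ and $Y$ lies in a triangle through $Z$ if $x$ and $y$ are now at distance $2$. Otherwise their distance is at least $4$. So $O(b^2)$ operations check $b^3$ triples, and an operation should cost about $b$. Parity arguments like this one are standard~\cite{AV14,HKNS15}, but they give a small constant gap. The reductions of~\cite{ABKZ22,JX23,ABF23} widen the gap by removing short cycles. A gap of $\alpha$ then costs a factor $\alpha$ in the exponent of the graph size.

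\paragraph{The approach of~\cite{AKK25}.} A related recursion appears in an algorithm for a different problem. Behnezhad and Ghafari~\cite{BG24} maintain an approximate matching by splitting the updates into batches and handling a small auxiliary graph directly during each batch. Assadi, Khanna, and Kiss~\cite{AKK25} observed that the auxiliary graph is itself an instance of the same dynamic problem, with few updates, and handed it to a recursive copy of the algorithm. The batch lengths are balanced so that all levels cost about the same, and $k$ levels give an exponent of about $1/k$. Each level loses a constant factor in a quality parameter. For matching, one boosting step at the top recovers this loss.

\paragraph{Our approach.} We apply a similar recursion to the reduction, where losses that multiply are exactly what we want. The reduction above sets the edges of its small graph directly, once per batch. We instead hand each edge to a recursive copy of the reduction. This copy is a two-terminal gadget that is short if the edge it currently represents lies in a triangle.

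If the input has a triangle, then each of its edges lies in a triangle, so all gadgets along the witness are short. If the input has none, then \emph{every} gadget is long. After $k$ levels, the distance is $O(2^k)$ in the first case and at least $4^k$ in the second, while the graph has size only $b^{O(k)}$. Replacing edges by gadgets is an old way to amplify a gap in static graphs~\cite{KMR97,ABP18}. The difficulty here is to keep so many gadgets up to date with few updates.

A gadget is cheap only if the questions it receives come in batches that concern the same blocks. We arrange this by writing vertices in base $b$ and letting a single counter enumerate the digits. A gadget at level $c$ is tied to fixed values of the first $c$ digits and reads the others from the counter. Each level has $O(b^3)$ times as many gadgets as the one above it, and these change $b^3$ times less often. So the number of updates grows by only a constant factor per level. To obtain a bound for all algorithms, and not just combinatorial ones, we replace triangles by simplices, using the layered graph of Lincoln, Vassilevska Williams, and Williams~\cite{LVW18}.

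Result~\ref{res:offline} uses recursion over batches in its usual direction. Each level runs the Thorup--Zwick construction, but it resumes from the sampling levels reached so far. A large loss in stretch can then be charged to progress that is never undone.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation and the Model}

We write $[b]=\{0,\ldots,b-1\}$. The integer $h\geq 2$ is a constant, and indices of the parts $V_0,\ldots,V_h$ are taken modulo $h+1$. Algorithms run on a word RAM, and $\Ot$ hides polylogarithmic factors. The distance between disconnected vertices is $\infty$.

The parameter $m$ bounds the number of vertices plus the number of edges at all times. A lower bound in terms of $m$ therefore also holds in terms of the number of vertices $n$.

An \textbf{$\alpha$-oracle} processes updates to a simple unweighted graph with two fixed vertices $s,t$. On a query, it returns a value in $[\dist(s,t),\alpha\cdot\dist(s,t)]$ with probability at least $2/3$. It may read the whole sequence of operations in advance. It has \textbf{times} $(t_p,t_u,t_q)$ if it handles $U$ updates and $Q$ queries in expected total time at most
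\[
t_p(m)+U\cdot t_u(m)+Q\cdot t_q(m).
\]
By running $O(\log Q)$ independent copies and taking medians, we can make all answers correct with probability at least $9/10$.

\subsection{Tools from Prior Work}

The first tool is the known link between Max-SAT and simplex detection. We include its short proof.

\begin{fact}[\cite{Wil05,LVW18}]\label{fact:maxsat}
If $h$-Simplex can be solved in $O(N^{h+1-\delta})$ time for some $\delta>0$, then Max-$h$-SAT on $n$ variables can be solved in $O(2^{(1-\delta')n})$ time for some $\delta'>0$.
\end{fact}
\begin{proof}
Split the variables evenly into $h+1$ groups, and let $V_i$ be the set of assignments to group $i$. Every clause misses some group; assign it to one such group. For each of the $\poly(n)$ vectors $(n_0,\ldots,n_h)$ of clause counts, let $E_i$ contain the partial assignments that satisfy exactly $n_i$ of the clauses assigned to $i$. The optimum is the largest $\sum_i n_i$ for which a simplex exists.
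\end{proof}

The second tool is used only in Section~\ref{sec:offline}. Let $H$ be a graph with positive edge lengths, and let $V(H)=A_0\supseteq\cdots\supseteq A_k\supseteq A_{k+1}=\emptyset$. The \textbf{pivot} $p_l(v)$ is a vertex of $A_l$ closest to $v$, provided that one is reachable. The \textbf{bunch} of $v$ is
\[
\Bunch(v)=\bigcup_{l=0}^{k}\{w\in A_l:\dist_H(v,w)<\dist_H(v,A_{l+1})\}.
\]

\begin{proposition}[\cite{TZ05}]\label{prop:tz}
For fixed $k$, the pivots and bunches of all vertices, with the distances to them, can be computed in time $\Ot\big(\sum_v(1+\deg v)\cdot(1+|\Bunch(v)|)\big)$.
\end{proposition}

\subsection{An Auxiliary Lemma on Layered Graphs}

Fix $b\geq 2$ and a direction $i\in\{0,\ldots,h\}$. Consider variables $y_0,\ldots,y_h$ with values in $[b]$. Following the reduction from hypercliques to cycles in~\cite{LVW18}, define a graph $\Lambda_i$ with layers $L_0,\ldots,L_h$:
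\begin{itemize}
\item For $0\leq r\leq h$, the vertices of $L_r$ are the assignments to all variables except $y_{i+r}$ and $y_{i+r+1}$.
\item For $1\leq r\leq h$, every assignment $\eta$ to all variables except $y_{i+r}$ is an edge of \textbf{type} $r$. It joins the restrictions of $\eta$ in $L_{r-1}$ and in $L_r$.
\end{itemize}
The graph has $(h+1)b^{h-1}$ vertices and $hb^h$ edges. It is simple, because the two endpoints of an edge determine all of its variables.

The layers $L_0$ and $L_h$ do not involve $y_i$. So an assignment $y^*$ to all variables except $y_i$ restricts to a vertex $\src(y^*)\in L_0$ and a vertex $\snk(y^*)\in L_h$. For each of the $b$ full assignments $y$ that extend $y^*$, the edges $y_{-(i+1)},\ldots,y_{-(i+h)}$ form a path from $\src(y^*)$ to $\snk(y^*)$. We call it the \textbf{path of $y$}.

\begin{lemma}\label{lem:layered}
Every walk in $\Lambda_i$ from $\src(y^*)$ to $\snk(y^*)$ either is the path of some $y$ extending $y^*$, or has at least $h+2$ edges.
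\end{lemma}
\begin{proof}
Edges join consecutive layers, so the walk has at least $h$ edges, and its length has the parity of $h$. Suppose it has exactly $h$ edges $\eta_1,\ldots,\eta_h$. Then $\eta_r$ has type $r$. The edges $\eta_r$ and $\eta_{r+1}$ share a vertex of $L_r$, so they agree on every variable other than $y_{i+r}$ and $y_{i+r+1}$.

In particular, all $h$ edges give $y_i$ the same value. Let $y$ extend $y^*$ by this value. Now consider a variable $y_{i+e}$ with $1\leq e\leq h$. If $e>1$, then $\eta_1,\ldots,\eta_{e-1}$ agree on it with each other and with $\src(y^*)$. If $e<h$, then $\eta_{e+1},\ldots,\eta_h$ agree on it with each other and with $\snk(y^*)$. The edge $\eta_e$ does not involve it. Hence $\eta_r=y_{-(i+r)}$ for all $r$.
\end{proof}

\section{A Key Intermediate Dynamic Problem}\label{sec:gadget}

Throughout this section, fix an instance of $h$-Simplex with $N=b^D$, where $b,D\geq 2$, and identify each $V_l$ with $[b]^D$. A \textbf{point} $x\in V_0\times\cdots\times V_h$ is then a table of digits $x_l^c$, for $0\leq l\leq h$ and $1\leq c\leq D$. Its $c$-th \textbf{column} is $x^c=(x_0^c,\ldots,x_h^c)$.

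\paragraph{The clock.} Time is given by a counter $\sigma=(\sigma^2,\ldots,\sigma^D)$, where each $\sigma^c\in[b]^{h+1}$. It takes every value once, in lexicographic order, with $\sigma^2$ changing fastest and $\sigma^D$ slowest. Each value is a \textbf{tick}. For $1\leq c\leq D$, a \textbf{level-$c$ batch} is a maximal run of ticks in which $(\sigma^{c+1},\ldots,\sigma^D)$ is constant. The number of level-$c$ batches is
\[
T_c:=b^{(h+1)(D-c)}.
\]
In particular, there are $T_1$ ticks.

\paragraph{Labels and lines.} A \textbf{label of level $c$} is a pair $(i,a)$. Here $i$ is a direction, and $a$ gives a value to every digit in columns $1,\ldots,c$ except $x_i^c$. At tick $\sigma$, the \textbf{line} of the label consists of the $b$ points that agree with $a$ and have $x^{c'}=\sigma^{c'}$ for all $c'>c$.

All points $x$ of the line have the same $x_{-i}$. The label is \textbf{on} if this tuple belongs to $E_i$, and \textbf{off} otherwise. The line, and so also the status of the label, is constant during each level-$c$ batch.

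\begin{Problem}\label{prob:key}
We are given a label of level $c$ and a \textbf{depth} $k\geq 0$ with $c+k\leq D$. The goal is to maintain a \textbf{gadget}: a simple graph with a fixed vertex set and two terminals, which starts without edges and may be updated before every tick. At every tick it must satisfy the following.
\begin{itemize}
\item \textbf{Off:} If the label is off, the terminals are disconnected.
\item \textbf{Short:} If the line contains a simplex, the terminals are at distance at most $3h^k-2$.
\item \textbf{Long:} If the instance has no simplex at all, the terminals are at distance at least $(h+2)^k$.
\end{itemize}
The \textbf{size} of the gadget is its number of non-terminal vertices plus the number of distinct edges that it ever contains.
\end{Problem}

Nothing is required of the distance when the label is on and all simplices lie off its line. This freedom lets the sub-gadgets of a gadget test other lines. The next lemma is the core of the paper.

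\begin{lemma}\label{lem:gadget}
Problem~\ref{prob:key} has a solution of size at most $3(hb^{h+1})^k-2$ that makes at most
\[
(8h^k-4)\cdot T_c
\]
updates in total. Given lookup tables for $E_0,\ldots,E_h$, the updates can be listed in $\Ot(h^kT_c)$ time. If $k\geq 1$, the terminals are never adjacent.
\end{lemma}

We prove the lemma by induction on $k$, for all labels at once.

\subsection{Base Case}

For $k=0$, the gadget is a single edge between the terminals, present exactly when the label is on. The Off property holds by definition. A line that contains a simplex belongs to a label that is on, so the distance is $1=3h^0-2$, which gives Short. Long holds because the terminals are distinct. The size is at most $1$, and there is at most one lookup and one update per level-$c$ batch.

\subsection{The Recursive Step}

Assume Lemma~\ref{lem:gadget} for depth $k$. Let $(i,a)$ be a label of level $c$, with $c+k+1\leq D$.

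Among the digits in columns $1,\ldots,c+1$, those not fixed by $a$ are $x_i^c$ and the $h+1$ digits of column $c+1$. We name them
\begin{equation}\label{eq:names}
z:=x_i^{c+1},\qquad y_i:=x_i^c,\qquad y_l:=x_l^{c+1}\quad\text{for }l\neq i.
\end{equation}
Thus $y_i$ is the digit that varies along the line. The digits $z$ and $(y_l)_{l\neq i}$ are read from the clock, and they change with every level-$c$ batch. We keep a separate copy of $\Lambda_i$ for each value of $z$, so that such a change only moves two edges.

\begin{Algorithm}[The gadget of depth $k+1$ for the label $(i,a)$]\label{alg:gadget}
~
\begin{enumerate}
\item Create terminals $s,t$. For each $z\in[b]$, create a copy of the vertices of $\Lambda_i$, called \textbf{block} $z$.
\item For each block $z$ and each edge $\eta$ of $\Lambda_i$, of type $r$, create a \textbf{child}. It is a gadget of depth $k$ for the label with direction $i+r$ whose digits are given by $a$, $z$, and $\eta$ through~\eqref{eq:names}. Its terminals are the endpoints of $\eta$ in block $z$, and its other vertices are new. Maintain all children recursively, with the same clock.
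\item At the start of each level-$c$ batch, delete the edges at $s$ and $t$. Let $z=\sigma_i^{c+1}$, and let $y_l^*=\sigma_l^{c+1}$ for $l\neq i$. If $(i,a)$ is on, join $s$ to $\src(y^*)$ and $t$ to $\snk(y^*)$, both in block $z$.
\end{enumerate}
\end{Algorithm}

Step~2 is well defined. Since $i+r\neq i$, the only digit of columns $1,\ldots,c+1$ that $a,z,\eta$ leave free is $y_{i+r}=x_{i+r}^{c+1}$. So the child has a label of level $c+1$, and $(c+1)+k\leq D$. Different children have different pairs of terminals, so the graph is simple. The terminals $s$ and $t$ are never adjacent, and Step~3 gives the Off property.

We first relate the line of the gadget to the lines of its children. Fix a tick, and let $z$ and $y^*$ be as in Step~3. For $y$ extending $y^*$, let $x(y)$ be the point whose first $c+1$ columns are given by $a,z,y$ and whose other columns are those of the clock.

\begin{claim}\label{clm:lines}
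The line of $(i,a)$ is $\{x(y):y\text{ extends }y^*\}$. For each such $y$ and each $1\leq r\leq h$, the child on the edge $y_{-(i+r)}$ of block $z$ has direction $i+r$, and its line contains $x(y)$.
\end{claim}
\begin{proof}
By~\eqref{eq:names}, column $c+1$ of $x(y)$ consists of $z$ and $y^*$, so it equals $\sigma^{c+1}$. Hence $x(y)$ agrees with $a$ and with the clock in all columns after $c$. Its remaining digit $x_i^c=y_i$ takes all $b$ values. This is the first statement.

The digits in the label of the child are those of $a$, $z$, and $y_{-(i+r)}$, and $x(y)$ agrees with all of them. It also agrees with the clock in all columns after $c+1$. This is the second statement.
\end{proof}

The two distance guarantees now follow from Lemma~\ref{lem:layered}.

\begin{claim}\label{clm:short}
If the line of $(i,a)$ contains a simplex, then $\dist(s,t)\leq 3h^{k+1}-2$.
\end{claim}
\begin{proof}
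By Claim~\ref{clm:lines}, the simplex is $x(y)$ for some $y$ extending $y^*$. The label is on, so both edges of Step~3 are present. The line of each of the $h$ children along the path of $y$ contains the simplex $x(y)$. By the Short property of the children,
\[
\dist(s,t)\leq 2+h(3h^k-2)\leq 3h^{k+1}-2,
\]
where we used $h\geq 2$.
\end{proof}

\begin{claim}\label{clm:long}
If the instance has no simplex, then $\dist(s,t)\geq(h+2)^{k+1}$.
\end{claim}
\begin{proof}
Let $P$ be a simple path from $s$ to $t$. If there is none, we are done. Otherwise $(i,a)$ is on, and $P$ without its first and last edges goes from $\src(y^*)$ to $\snk(y^*)$ inside block $z$ and its children.

A child meets the rest of the graph only at its two terminals. So this part of $P$ splits into subpaths, each of which crosses one child from one terminal to the other. The crossed children form a walk in $\Lambda_i$ from $\src(y^*)$ to $\snk(y^*)$. By the Off property, all their labels are on.

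Suppose this walk is the path of some $y$ extending $y^*$, and let $x=x(y)$. By Claim~\ref{clm:lines}, $x$ lies on the line of $(i,a)$, so $x_{-i}\in E_i$. For each $1\leq r\leq h$, it also lies on the line of a crossed child with direction $i+r$, so $x_{-(i+r)}\in E_{i+r}$. Then $x$ is a simplex, a contradiction.

By Lemma~\ref{lem:layered}, $P$ therefore crosses at least $h+2$ children. By the Long property, each crossing uses at least $(h+2)^k$ edges.
\end{proof}

It remains to count. The number of children is large, but they change correspondingly less often than their parent.

\begin{claim}\label{clm:count}
The gadget has size at most $3(hb^{h+1})^{k+1}-2$ and makes at most $(8h^{k+1}-4)T_c$ updates.
\end{claim}
\begin{proof}
The number of children is $\beta:=b\cdot hb^h=hb^{h+1}\geq 16$. The blocks have $(h+1)b^h$ vertices in total, and Step~3 uses at most $2b^h$ distinct edges. Since $(h+3)b^h\leq 5\beta/4$, the size is at most
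\[
\tfrac54\beta+\beta(3\beta^k-2)\leq 3\beta^{k+1}-2.
\]
Step~3 makes at most $4$ updates per level-$c$ batch. Each child has level $c+1$, and $b^{h+1}\cdot T_{c+1}=T_c$. So the number of updates is at most
\[
4T_c+hb^{h+1}\cdot(8h^k-4)T_{c+1}=(8h^{k+1}-4h+4)T_c\leq(8h^{k+1}-4)T_c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
The base case and Claims~\ref{clm:short}, \ref{clm:long}, and~\ref{clm:count} give everything except the listing time. To list the updates, we visit every gadget in the recursion once per batch of its own level. A visit forms one tuple, looks it up, and outputs at most four updates, in $O(hD)=O(\log N)$ time. The recurrence in Claim~\ref{clm:count} also bounds the number of visits. Creating the gadgets and their vertices takes time nearly linear in the size bound, which is $O(h^kT_c)$ because $c+k\leq D$.
\end{proof}

\section{A Lower Bound for Fully Dynamic Distance Oracles}\label{sec:main}

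The formal version of Result~\ref{res:main} is as follows. It allows queries to be slower than updates.

\begin{theorem}\label{thm:main}
Fix $h\geq 2$ and $\alpha\geq 1$, and let
\[
k=\big\lceil\log_{1+2/h}(3\alpha)\big\rceil,\qquad\lambda=\frac{1}{(h+1)k+h}.
\]
Suppose that, for some $\delta>0$, there is an $\alpha$-oracle with times
\[
t_p=\poly(m),\qquad t_u=O(m^{\lambda-\delta}),\qquad t_q=O(m^{(h+1)\lambda-\delta}).
\]
Then $h$-Simplex has a randomized $O(N^{h+1-\delta'})$-time algorithm for some $\delta'>0$. The reduction is combinatorial.
\end{theorem}

We first state the reduction for general parameters, so that we can reuse it below.

\begin{lemma}\label{lem:reduction}
Let $b\geq 2$, $k\geq 1$, and $D\geq k+1$. An instance of $h$-Simplex with $N=b^D$ can be turned into a sequence of
\[
U\leq 8h^k\cdot\frac{N^{h+1}}{b}\ \text{ updates}\qquad\text{and}\qquad Q=\frac{N^{h+1}}{b^{h+1}}\ \text{ queries}
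\]
in $\Ot(h^kN^{h+1}/b)$ time. The number of vertices plus the number of distinct edges ever present is at most $3h^kb^{(h+1)k+h}$. If $\alpha\leq\frac13(1+2/h)^k$, then $\alpha$-approximate answers to the queries determine whether the instance has a simplex.
\end{lemma}
\begin{proof}
There are $b^h$ labels of level $1$ with direction $0$. For each of them, take the gadget of depth $k$ from Lemma~\ref{lem:gadget}. Let all these gadgets share their terminals $s,t$ and no other vertex. The graph is simple, because $s$ and $t$ are never adjacent. At every tick, update the gadgets and then make one query.

We have $Q=T_1=N^{h+1}/b^{h+1}$ and $U\leq b^h\cdot 8h^kT_1$. The bound on the size follows by summing over the gadgets. The lookup tables take $O(N^h)$ time to build, which is within the stated time.

A simple $s$--$t$ path stays inside one gadget. So if there is no simplex, every answer is at least $(h+2)^k$, by the Long property.

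Suppose instead that $x$ is a simplex. Consider the tick $\sigma=(x^2,\ldots,x^D)$ and the label with direction $0$ and digits $x_1^1,\ldots,x_h^1$. Its line contains $x$. By the Short property, the answer at this tick is less than $3\alpha h^k\leq(h+2)^k$. Hence a simplex exists if and only if some answer is less than $(h+2)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta\leq\lambda$. Let $t_p=O(m^C)$, and choose the constant $D=\max\{k+1,\lceil C/\lambda\rceil\}$. Set $b=\lceil N^{1/D}\rceil$, and pad every part to size $b^D$ with elements that lie in no face. This increases $N$ by a constant factor and creates no simplex.

Apply Lemma~\ref{lem:reduction}. The choice of $k$ gives $\alpha\leq\frac13(1+2/h)^k$, and we have $m=O(b^{1/\lambda})$. The three parts of the oracle's running time are
\[
t_p=O(b^{C/\lambda})=O(N),
\]
\[
U\cdot t_u=O\Big(\frac{N^{h+1}}{b}\cdot b^{1-\delta/\lambda}\Big),\qquad
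Q\cdot t_q=O\Big(\frac{N^{h+1}}{b^{h+1}}\cdot b^{h+1-\delta/\lambda}\Big).
\]
Including the time to generate the sequence and the $O(\log Q)$ repetitions, the expected total time is
\[
\Ot\big(N^{h+1}\cdot b^{-\delta/\lambda}\big)=\Ot\big(N^{h+1-\delta/(\lambda D)}\big).
\]
Stopping after ten times this bound gives an algorithm that is correct with probability at least $4/5$.
\end{proof}

For fixed $h$ and $\alpha\geq 2$ we have $k=O(\log\alpha)$, so $\lambda=\Omega(1/\log\alpha)$. This proves Result~\ref{res:main}.

\subsection{Removing the Assumption of Constant Stretch}

The reduction remains useful when $k$ grows with $N$. The saving it gives is then subpolynomial. So the next statement does not contradict the hypothesis, but it would be a major improvement over the algorithms we know for $h\geq 3$.

\begin{corollary}\label{cor:subpoly}
Let $\alpha(m)$ and $\tau(m)$ be nondecreasing and efficiently computable. Suppose there is an $\alpha(m)$-oracle with times $(m\tau,\tau,\tau)$.
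\begin{enumerate}
\item If $\alpha,\tau\leq 2^{o(\sqrt{\log m})}$, then $h$-Simplex can be solved in $N^{h+1}/2^{\omega(\sqrt{\log N})}$ time.
\item If $\alpha,\tau\leq\poly(\log m)$, then $h$-Simplex can be solved in $N^{h+1-\Omega(1/\log\log N)}$ time.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $k=\lceil\log_{1+2/h}(3\alpha(N^{h+2}))\rceil$, $D=k+1$, and $b=\lceil N^{1/D}\rceil$. In both cases $k=o(\sqrt{\log N})$. Padding to size $b^D$ increases $N$ by a factor of at most $2^D$. In Lemma~\ref{lem:reduction}, each of $m$, $U$, and $Q$ is then at most $2^{O(k)}N^{h+1}/b$, which is at most $N^{h+2}$ for large $N$. So the stretch condition of the lemma holds, and the total time is
\[
\Ot\Big(N^{h+1}\cdot\frac{2^{O(k)}\cdot\tau(N^{h+2})}{N^{1/(k+1)}}\Big).
\]
In the first case, the denominator is $2^{\omega(\sqrt{\log N})}$ and the numerator is $2^{o(\sqrt{\log N})}$. In the second case, $k=O(\log\log N)$ and the numerator is polylogarithmic.
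\end{proof}

\subsection{Removing Insertions or Deletions}

Our sequence of updates is known in advance. The folklore rollback technique therefore extends the bound to partially dynamic oracles with worst-case guarantees.

\begin{corollary}\label{cor:partial}
Theorem~\ref{thm:main} also holds for online incremental oracles and for online decremental oracles, if $t_u$ and $t_q$ are worst-case times.
\end{corollary}
\begin{proof}
By logging memory writes, we can undo the latest operation in the time it took to perform.

For an incremental oracle, note that the lifetimes of the edges form at most $U$ intervals of ticks. Split each of them into $O(\log Q)$ dyadic intervals, and traverse the tree of dyadic intervals depth first. On entering a node, insert the edges assigned to it. On leaving the node, undo these insertions. At a leaf, the oracle has seen an insertion-only sequence that produces the graph of that tick, so we make the query and undo it. This uses $O(U\log Q)$ insertions.

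For a decremental oracle, preprocess the graph of all edges that are ever present. It has size at most $m$ by Lemma~\ref{lem:reduction}. Then do the same with the at most $U+m$ intervals during which edges are absent. In both cases, the time in the proof of Theorem~\ref{thm:main} grows by a logarithmic factor.
\end{proof}

\section{A Matching Offline Algorithm}\label{sec:offline}

We now prove Result~\ref{res:offline}. In this section, edges have positive lengths, a query may name any two vertices, and $k$ is a constant.

\begin{theorem}\label{thm:offline}
There is a randomized algorithm that is given a sequence of $M$ insertions, deletions, and distance queries on an initially empty graph, and answers all queries with stretch $6^k$. With high probability, it runs in $\Ot(M^{1+3/k})$ time.
\end{theorem}

If the graph never has more than $m$ edges, we cut a long sequence into pieces of $m$ operations, and start each piece by inserting the current edges. This gives the amortized time $\Ot(m^{3/k})$ of Result~\ref{res:offline}.

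The algorithm divides time recursively, as in~\cite{Epp94,CGHPS20}. What is new is that the sampling levels of~\cite{TZ05} are inherited through the recursion.

Let $B=\max\{2,\lceil M^{1/k}\rceil\}$, and pad the sequence to length $B^k$ with empty operations. Form a complete $B$-ary tree of depth $k$ whose nodes are \textbf{batches} of consecutive operations. We regard every insertion as creating a new edge.

For a batch $I$, let $S_I$ be the set of at most $2|I|$ vertices named by its operations. Let $G_I$ consist of the edges that are inserted before $I$ and are not deleted until after $I$. If $J$ is a child of $I$, then $G_I\subseteq G_J$, and every edge of $G_J\setminus G_I$ is inserted or deleted in $I$. So there are at most $|I|$ such edges, and their endpoints lie in $S_I$.

Each batch $I$ gets a graph $H_I$, whose vertex set contains $S_I$, and a \textbf{rank} $r_I(v)\in\{0,\ldots,k\}$ for each vertex of $H_I$.

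\begin{Algorithm}[The algorithm of Theorem~\ref{thm:offline}]\label{alg:offline}
At the root $I$, the graph $H_I$ has vertex set $S_I$ and no edges, and all ranks are $0$. For each child $J$ of a batch $I$, do the following.
\begin{enumerate}
\item Let $H=H_I\cup(G_J\setminus G_I)$.
\item For each $v\in V(H)$, draw an independent $g_v\geq 0$ with $\Pr[g_v\geq j]=B^{-j}$. Set $r_J(v)=\min\{k,\,r_I(v)+g_v\}$.
\item Compute pivots and bunches in $H$ for the sets $A_l=\{v:r_J(v)\geq l\}$.
\item For each $v\in S_J$ and each $w\neq v$ that is a pivot of $v$ or lies in $\Bunch(v)$, put an edge $(v,w)$ of length $\dist_H(v,w)$ in $H_J$. The vertices of $H_J$ are $S_J$ and the endpoints of these edges.
\item If $J$ is a single query, answer it with the exact distance in $H_J$.
\end{enumerate}
\end{Algorithm}

One round of the Thorup--Zwick construction can stretch a path by a factor $\Theta(k)$. We show that this happens only when the path moves to vertices of much higher rank. For a rank function $r$, define the \textbf{cost} of an edge $(u,v)$ of length $\ell$ as
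\[
\cost_r(u,v)=\ell\cdot 2^{\,k-\max\{r(u),r(v)\}}\in[\ell,2^k\ell].
\]
The cost of a walk is the sum of the costs of its edges.

\begin{claim}\label{clm:cost}
Let $P$ be a walk in $H$ between two vertices $u,v\in S_J$. Then $H_J$ has a $u$--$v$ walk $P'$ with $\cost_{r_J}(P')\leq 3\cdot\cost_{r_I}(P)$.
\end{claim}
\begin{proof}
Let $\ell$ be the length of $P$, and let $l$ be the largest value of $r_I$ on $P$. Then $\cost_{r_I}(P)\geq 2^{k-l}\ell$. Ranks never decrease, so $P$ meets $A_l$, and $\dist_H(u,A_l)\leq\ell$.

We run the query procedure of~\cite{TZ05}, starting from level $l$. At step $j=0,1,\ldots$, we have an endpoint $v_j\in\{u,v\}$ with $\dist_H(v_j,A_{l+j})\leq(j+1)\ell$, where $v_0=u$. Let $w=p_{l+j}(v_j)$, and let $v_{j+1}$ be the other endpoint. Then $\dist_H(v_{j+1},w)\leq(j+2)\ell$. If $w\in\Bunch(v_{j+1})$, we stop. Otherwise $\dist_H(v_{j+1},A_{l+j+1})\leq(j+2)\ell$, and we go on to step $j+1$. Since $A_{k+1}=\emptyset$, we stop with $l+j\leq k$.

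At that point, $H_J$ contains a $u$--$v$ walk through $w$ of length at most $(2j+3)\ell$. All of its edges are incident to $w$, and $r_J(w)\geq l+j$. So its cost is at most
\[
(2j+3)\cdot 2^{k-l-j}\ell\leq 3\cdot 2^{k-l}\ell\leq 3\cdot\cost_{r_I}(P).\qedhere
\]
\end{proof}

\begin{claim}\label{clm:stretch}
Let $I$ be a batch at depth $d$.
\begin{enumerate}
\item Every edge $(u,v)$ of $H_I$ has length at least $\dist_{G_I}(u,v)$.
\item If $u,v\in S_I$ are connected in $G_I$, then $H_I$ has a $u$--$v$ walk whose cost under $r_I$ is at most $3^d\cdot 2^k\cdot\dist_{G_I}(u,v)$.
\end{enumerate}
\end{claim}
\begin{proof}
At the root, both graphs have no edges. Assume the claim for $I$, and let $J$ be a child of $I$. Since $G_I\subseteq G_J$, every edge of $H$ is at least as long as the distance between its endpoints in $G_J$. This gives the first statement for $J$.

For the second, take a shortest $u$--$v$ path in $G_J$, where $u,v\in S_J\subseteq S_I$. It splits into edges of $G_J\setminus G_I$ and subpaths of $G_I$ with both ends in $S_I$. Keep the edges, each of which costs at most $2^k$ times its length. Replace each subpath by the walk in $H_I$ that the induction hypothesis gives. The result is a walk in $H$ of cost at most $3^d2^k\dist_{G_J}(u,v)$ under $r_I$. Now apply Claim~\ref{clm:cost}.
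\end{proof}

Finally, we check that inheriting ranks does not make the bunches large.

\begin{claim}\label{clm:bunch}
With high probability, every bunch computed by Algorithm~\ref{alg:offline} has size $O(B\log M)$.
\end{claim}
\begin{proof}
Fix a batch $J$ with parent $I$, and condition on $H$ and $r_I$. Fix $l<k$, and condition also on $A_l$. Each vertex of $A_l$ belongs to $A_{l+1}$ independently, with probability $1$ if its old rank exceeds $l$ and with probability $1/B$ otherwise. Level $l$ contributes $q$ or more vertices to $\Bunch(v)$ only if none of the $q$ vertices of $A_l$ closest to $v$ belongs to $A_{l+1}$. This has probability at most $(1-1/B)^q$.

Level $k$ contributes at most $|A_k|$ vertices. Imagine that $g_v$ is drawn at every batch for all of the at most $2B^k$ vertices. A vertex can lie in $A_k$ only if $k$ independent draws sum to at least $k$. This means that at least $k$ of the first $2k-1$ underlying coin flips succeed, which has probability at most $4^kB^{-k}$. These events are independent over the vertices, and the expected number that occur is at most $2\cdot 4^k$. By a Chernoff bound, $|A_k|=O(\log M)$ with high probability.

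A union bound over batches, vertices, and levels finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
If a leaf $J$ is a query, then $G_J$ is the graph at the time of the query, and $S_J$ contains both of its vertices. Length is at most cost, so Claim~\ref{clm:stretch} with $d=k$ shows that the answer has stretch at most $3^k\cdot 2^k=6^k$.

For the running time, assume the event of Claim~\ref{clm:bunch}. Then every $H_I$ has $\Ot(B|I|)$ vertices and edges, and so does the graph $H$ built for each child of $I$. After computing the lifetime of every edge once, we find $G_J\setminus G_I$ by scanning $I$. By Proposition~\ref{prop:tz}, each child takes $\Ot(B^2|I|)$ time, so all children of $I$ take $\Ot(B^3|I|)$ time. The batches at each of the $k$ depths have total length $B^k=O(M)$. The total time is therefore $\Ot(B^3M)=\Ot(M^{1+3/k})$.
\end{proof}

Taking $k=\lfloor\log_6\alpha\rfloor$ and comparing with Theorem~\ref{thm:main}, we conclude that, under the $h$-Simplex Hypothesis for any fixed $h\geq 3$, the optimal amortized time of an offline oracle with constant stretch $\alpha\geq 6$ is $m^{\Theta(1/\log\alpha)}$.

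\end{document}
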